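\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fS}{\mathfrak{S}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\NS}{NS}
\newtheorem{Th}{Theorem}
\newtheorem{Co}{Corollary}
\newtheorem{Pro}{Proposition}
\newtheorem{Def}{Definition}
\newtheorem{Lm}{Lemma}
\newtheorem{Rk}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[New non-K\"ahler holomorphic symplectic manifolds]
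{Twisted spectral sheaves and new non-K\"ahler holomorphic symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct compact simply connected non-K\"ahler holomorphic symplectic
manifolds which are not deformations of Bogomolov--Guan manifolds. They form
infinitely many deformation classes in every even dimension at least four.
They parametrize spectral sheaves on an abelian surface, twisted by a gerbe
of infinite order, and are distinguished by the torsion of their second
homology. We also show that compact moduli spaces of sheaves on primary Kodaira
surfaces need not be deformations of Douady spaces of points.
\end{abstract}

\keywords{non-K\"ahler holomorphic symplectic manifolds, twisted sheaves,
spectral covers, Lagrangian fibrations, Kodaira surfaces}
\subjclass{32J18, 14J42, 14D20, 14F22, 32Q55}
\maketitle

\section{Introduction}

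Compact simply connected holomorphic symplectic manifolds have a rich theory
when they are K\"ahler, and most of the known examples come from moduli of
sheaves on K3 or abelian surfaces (see \cite{Be}, \cite{Y}). Guan
\cite{Gu1}, \cite{Gu2} discovered that there are also examples which cannot be
deformed to K\"ahler manifolds, and Bogomolov \cite{Bo} obtained them from the
Douady spaces of points of a primary Kodaira surface. The deformations,
automorphisms and cohomology of these Bogomolov--Guan manifolds are studied in
\cite{KV}, \cite{BKKY}, \cite{KR}. They have remained the only known series of
their kind. In \cite[\S1]{KR} it is recorded as open whether they exhaust the
non-K\"ahler deformation types, and whether the number of types is finite,
even in dimension four.

We answer both questions in the negative. For all $n\ge3$ and $d\ge1$ we
construct a compact simply connected holomorphic symplectic manifold $Q$ of
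dimension $2n-2$ with
$$h^{2,0}(Q)=1,\qquad H_2(Q,\Z)\simeq\Z^6\oplus\Z/d .$$
It does not have the homotopy type of a compact K\"ahler manifold. If $n$ does
not divide $d$, it does not have the homotopy type of a Bogomolov--Guan
manifold either, see Theorem \ref{main}.

The idea comes from the work of Br\^inz\u anescu, Halanay and Trautmann
\cite{BHT}, which builds on \cite{Ca} and \cite{BM}. They show that a
non-K\"ahler principal elliptic bundle $X\to B$ with fibre $E$ is
Fourier--Mukai dual to the product $B\times E$ with a gerbe of infinite order,
and that fibrewise semistable bundles on $X$ become twisted sheaves on their
spectral covers. When $X$ is a Kodaira surface, the spectral covers are curves
on an abelian surface, and the failure of the K\"ahler property is carried by
the gerbe alone. This second description makes sense for abelian surfaces and
gerbes which do not come from any $X$. Our manifolds are spaces of twisted
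spectral sheaves in that generality.

Locally over their base they agree with Debarre's Lagrangian fibration
\cite{De} on a manifold of generalized Kummer type. Such regluings are known as
Shafarevich--Tate twists, and have been studied by Markman \cite{Ma}, Abasheva
and Rogov \cite{AR}, and Abasheva \cite{Ab}. Their relation with gerbes appears
in \cite{DP} for curves of genus one and in \cite{HM} for curves on K3 surfaces.
The closest earlier work is \cite{Ab}. There it is proved that twists by flows
of vertical vector fields have $h^{2,0}=1$ and $b_1=0$, and a Leray differential
is used to decide when $b_2$ drops by one, in which case the twist is not
K\"ahler. Abasheva has also announced that Bogomolov--Guan manifolds are twists
of generalized Kummer varieties of products of elliptic curves (see
\cite[\S1.3]{KR}). What we add is an explicit lattice of twists, the computation
of that differential over the integers, and an invariant which separates the
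resulting manifolds from the known ones.

In the second section we collect what is needed about a linear system on an
abelian surface, its vanishing cycles and its compactified Jacobians. In the
third section we twist by a gerbe and construct $Q$ together with its symplectic
form. The fourth section computes $\pi_1(Q)$ and $H_2(Q,\Z)$. In the fifth
section we show that a Bogomolov--Guan manifold of dimension $2n-2$ has an
element of order $n$ in its second homology, and deduce the main theorem.

The appendix returns to the Kodaira surfaces themselves. Toma \cite{To} found
compact holomorphic symplectic moduli spaces of sheaves on them. Those of rank
two and dimension two are again Kodaira surfaces \cite{AMT}, and Boulter
\cite{Bou} asks whether all of them are deformations of Douady spaces of points.
We give counterexamples in every even dimension at least four.

\section{Curves on an abelian surface}

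We fix $n\ge3$ and put $m=n-1$. Sheaves are taken in the classical topology, and
$R$ denotes one of the rings $\Z$, $\Z/k$, $\bR$. We shall often remove a closed
analytic subset of codimension at least two from a complex manifold. This does
not change $\pi_1$ or $H^i(-,R)$ for $i\le2$, and the restriction map on
$H^3(-,R)$ is injective.

Let $A$ be an abelian surface and $L$ an ample line bundle of type $(1,n)$ such
that all curves of $P:=|L|\simeq\bP^m$ are integral. This holds if $L$ generates
$\NS(A)$, hence for very general $(A,L)$. The curves have arithmetic genus
$n+1$. Since $n\ge3$ and there is no fixed component, $L$ has no base points
\cite[\S10.1]{BL}. In a suitable basis of $H^1(A,\Z)$ we have
\begin{equation}\label{ell}
\ell:=c_1(L)=e_1e_2+n\,e_3e_4 .
\end{equation}
Let $f\in H^2(P,\Z)$ be the hyperplane class, let $\cC\subset P\times A$ be the
universal curve, a divisor of class $f+\ell$, and let $p:\cC\to P$ be the
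projection. As $\cC$ is a $\bP^{m-1}$-bundle over $A$, it is smooth,
$H^1(\cC,R)=H^1(A,R)$, and
\begin{equation}\label{cohC}
H^2(\cC,R)=H^2(A,R)\oplus Rf,\qquad H^3(\cC,R)=H^3(A,R)\oplus fH^1(A,R).
\end{equation}

Let $\bar J^e\to P$ be the relative compactified Jacobian, parametrizing torsion
free sheaves of rank one and degree $e$ on the curves of $P$. Regard such a
sheaf $\cF$ as a sheaf on $A$, and let $s(\cF)\in A$ be the sum of the
zero-cycle $-c_2(\cF)$. If $\cN=\cO_C(\sum k_ix_i)$ has degree zero, the $x_i$
being smooth points of $C$, then
$$s(\cF\otimes\cN)=s(\cF)+\Nm(\cN),\qquad \Nm(\cN):=\textstyle\sum k_ix_i\in A .$$
We shall use the following result, see \cite[Th.~0.1, 0.2]{Y} and \cite{De}.

\begin{Th}\label{Yo}
For every $e$ the fibre $K^e:=s^{-1}(0)\subset\bar J^e$ is a projective manifold
of dimension $2m$, the space $H^0(K^e,\Omega^2)$ is spanned by a symplectic
form, and $K^e\to P$ is a Lagrangian fibration.
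\end{Th}

For each $C\in P$ the composition of $\Pic^0(A)\to\Pic^0(C)$ with $\Nm$ is an
isogeny. Hence the kernel $G$ of $\Nm:\Pic^0(\cC/P)\to P\times A$ is a smooth
group over $P$, and the sheaves of holomorphic sections form an exact sequence
\begin{equation}\label{norm}
0\to\cG\to\cJ\xrightarrow{\Nm}\cO_P(A)\to0,\qquad
\cJ=R^1p_*\cO_\cC/R^1p_*\Z .
\end{equation}
On period lattices $\Nm$ induces, up to sign, the Gysin map
$$\nu:R^1p_*\Z\to H^3(A,\Z)\simeq H_1(A,\Z).$$
This is clear for smooth curves, and follows everywhere because the target is a
constant sheaf. Line bundles are dense in the fibres of $\bar J^e\to P$ by
\cite{AIK}. Using the action of $\Pic^0(A)$, we see that the fibres of
$K^e\to P$ have pure dimension $m$ and that line bundles are dense in them too.
So the line bundles in $K^e$ form a $G$-torsor over $P$ whose complement has
codimension at least two. For $e=0$ this torsor is $G$.

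Let $\Delta\subset P$ be the locus of singular curves, and let $P^\circ\subset P$
be the Zariski open set of curves which are smooth or have one node as their
only singularity.

\begin{Lm}\label{nodes}
The complement of $P^\circ$ has codimension at least two.
\end{Lm}

\begin{proof}
Take a component of $\Delta$ of dimension $m-1$. Only finitely many translations
preserve $L$, so the translates of its curves form a family of dimension
$m+1=n$. Let $\tilde C\to A$ be the normalization of a general member, $g\le n$
its genus and $D$ its ramification divisor. By the lemma of Arbarello and
Cornalba \cite{AC}, the dimension of the family is at most $h^0$ of the normal
sheaf of $\tilde C\to A$ modulo torsion. This sheaf is $\omega_{\tilde C}(-D)$,
so
$$n\le h^0(\omega_{\tilde C}(-D))\le g\le n .$$
Thus $g=n$, and $D=0$ because $\omega_{\tilde C}$ has no base points. The curve
therefore has a single singular point, which is a node.
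\end{proof}

Since $\cC$ is smooth, $\Delta\cap P^\circ$ is smooth, and near a node the family
is given by $xy=u$, where $u$ is a local equation of $\Delta$. Fix a smooth curve
$C\in P$ and put
$$\Lambda:=\ker\big(H_1(C,\Z)\to H_1(A,\Z)\big).$$
The map is onto by the Lefschetz theorem, so the fibre $F$ of $G$ at $C$ is a
connected torus with $H_1(F,\Z)=\Lambda$. Let $\theta\in H^2(F,\Z)$ be the
restriction to $\Lambda$ of the intersection form of $C$. The monodromy around
$\Delta$ is given by the transvections $x\mapsto x\pm\theta(x,\delta)\delta$ in
the vanishing cycles $\delta$.

\begin{Lm}\label{van}
(i) The vanishing cycles generate $\Lambda$, and up to sign they form one orbit
of the monodromy group.

(ii) For each vanishing cycle $\delta$ there is $y\in\Lambda$ with
$\theta(y,\delta)=1$.

(iii) The monodromy invariants in $H^2(F,R)$ form a free $R$-module with basis
$\theta$.
\end{Lm}

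\begin{proof}
(i) By Lemma \ref{nodes} and Bertini's theorem a general line in $P$ is a
Lefschetz pencil, so its vanishing cycles generate $\Lambda$, see \cite{La}.
Each irreducible component of $\Delta$ contributes one orbit up to sign.

Let $\Sigma\subset\cC$ be the critical locus of $p$. Since $\Omega^1_A$ is
trivial, $\Sigma$ is cut out by two sections of the ample bundle
$\cO(1)\boxtimes L$, and it is finite over $\Delta$. So it is a complete
intersection of ample divisors of dimension $m-1\ge1$, and is connected. It
suffices to compare two components of $\Sigma$ through a common point $(C_0,x)$.
A general pencil through $C_0$ defines near $x$ a function with an isolated
critical point. A nearby Lefschetz pencil gives a morsification of it, with
critical points on both components. The vanishing cycles of an isolated
singularity form, up to sign, one orbit under the group generated by their
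transvections \cite[\S3.2]{AGV}. Hence the two components give the same orbit.

(ii) By (i), the ideal $\theta(\Lambda,\delta)=k\Z$ is independent of $\delta$,
and $\theta$ is divisible by $k$. The orthogonal complement of $\Lambda$ in the
unimodular lattice $H_1(C,\Z)$ is $H^1(A,\Z)$, with a form of type $(1,n)$. So
$\Lambda^*/\Lambda\simeq(\Z/n)^2$. If $k>1$, this group would need
$\operatorname{rank}\Lambda=2m\ge4$ generators.

(iii) Let $\omega$ be an invariant alternating form on $\Lambda$ with values in
$R$. Invariance under the transvection in $\delta$ means
$\theta(y,\delta)\omega(x,\delta)=\theta(x,\delta)\omega(y,\delta)$ for all
$x,y$. By (ii) there is a unique $c_\delta\in R$ with
$\omega(-,\delta)=c_\delta\theta(-,\delta)$. By (i), $c_\delta=c$ does not depend
on $\delta$, and $\omega=c\,\theta$.
\end{proof}

We end the section with the cohomology of $R^1p_*R$.

\begin{Lm}\label{res}
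Let $g:Y\to P$ be a holomorphic map which has local sections at all points of
$P$, and let $x\in H^3(P^\circ,R)$. If $g^*x$ is the restriction of a class on
$Y$, then $x=0$.
\end{Lm}

\begin{proof}
As $H^3(P,R)=0$, the group $H^3(P^\circ,R)$ injects into
$H^4_{P\setminus P^\circ}(P,R)$. This is the free module on the components of
$P\setminus P^\circ$ of codimension two, and the coefficient of a component can
be computed near a general point of it. Pulling back by a local section shows
that $x$ extends across such a point. So all coefficients vanish.
\end{proof}

\begin{Lm}\label{R1}
Let $U=P$ or $U=P^\circ$, and let $\ell^\perp\simeq\Z^5$ be the orthogonal
complement of $\ell$ in $H^2(A,\Z)$.

(i) $H^0(U,R^1p_*R)=H^1(A,R)$ and $H^1(U,R^1p_*R)=\ell^\perp\otimes R$.

(ii) The Leray spectral sequence defines an injective map
$$\epsilon:H^3(A,R)\oplus fH^1(A,R)=H^3(\cC,R)\to H^2(U,R^1p_*R).$$
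On the summand $fH^1(A,R)=H^2(U,H^1(A,R))$ it is induced, up to sign, by the
inclusion of the constant sheaf $H^1(A,R)$ in $R^1p_*R$.
\end{Lm}

\begin{proof}
The curves are integral, so $R^2p_*R=R$, and $R^3p_*R=0$. Since $\ell$ is
primitive, some class in $H^2(A,\Z)$ has degree one on the curves. Hence the
differentials leaving $E^{0,2}$ vanish. Those arriving at $E^{2,0}$ vanish by
\eqref{cohC}, and those arriving at $E^{3,0}$ vanish by Lemma \ref{res}. Now (i)
follows from \eqref{cohC}.

Moreover $E_2^{1,2}=H^1(U,R)=0$. So there is a map
$H^3(p^{-1}U,R)\to H^2(U,R^1p_*R)$ with kernel $p^*H^3(U,R)$. By Lemma \ref{res}
this kernel meets the subgroup $H^3(\cC,R)$ trivially. The last assertion
follows by comparison with the spectral sequence of $U\times A\to U$.
\end{proof}

\section{The twisted spectral sheaves}

Recall from \cite{Ca}, \cite[\S4]{BHT} that a sheaf twisted by
$\alpha\in H^2(\cO^*)$ is a collection of local sheaves with gluing isomorphisms
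whose triple products are a fixed cocycle representing $\alpha$. We shall let
the gerbe on $A$ depend on the curve. Fix a class $0\ne a\in H^1(A,\Z)$ and put
$$h_a:=a\cup(f-\ell)\in H^3(P\times A,\Z).$$
Since $H^3(P\times A,\cO)=0$, there is a class $\alpha\in H^2(P\times A,\cO^*)$
with image $h_a$ under the exponential sequence. Its restriction to
$\{C\}\times A$ has topological class $-a\ell\ne0$, and so has infinite order.
The reason for this choice of $h_a$ is the identity
\begin{equation}\label{key}
h_a\cup[\cC]=a\,(f-\ell)(f+\ell)=af^2 .
\end{equation}

\begin{Pro}\label{cocycle}
There are an open cover $\{U_i\}$ of $P$ and $\alpha$-twisted line bundles
$\cN_i$ on $p^{-1}U_i$ with the following properties.

(i) The line bundles $\cN_{ij}=\cN_i^{-1}\otimes\cN_j$ define a cocycle
$t=(t_{ij})$ with values in $\cG$.

(ii) The image of $t$ under $H^1(P,\cJ)\to H^2(P,R^1p_*\Z)$ is
$\pm\epsilon(h_a|_\cC)$.
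\end{Pro}

\begin{proof}
We have $R^2p_*\cO^*=0$, because $R^2p_*\cO=0$ and $R^3p_*\Z=0$. So twisted line
bundles $\cN_i$ exist locally over $P$. The fibre degrees of the $\cN_{ij}$ form
an integral cocycle, which is a coboundary as $H^1(P,\Z)=0$. After tensoring the
$\cN_i$ with multiples of local sections of $p$, the $\cN_{ij}$ have degree zero
and define a cocycle $t$ in $\cJ$.

Refining the cover, write $\cN_{ij}\simeq\exp(v_{ij})$ with
$v_{ij}\in H^1(p^{-1}U_{ij},\cO)$. The image of $t$ in $H^2(P,R^1p_*\Z)$ is
represented by $\lambda_{ijk}=v_{ij}+v_{jk}+v_{ki}$. Each $v_{ij}$ is the
coboundary of a continuous cochain, and so gives a continuous trivialization of
$\cN_{ij}$. Their product on the canonically trivial bundle
$\cN_{ij}\otimes\cN_{jk}\otimes\cN_{ki}$ is a continuous function
$p^{-1}U_{ijk}\to\C^*$, whose homotopy class on the fibres is
$\pm\lambda_{ijk}$. By construction these functions are a \v Cech cocycle for
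the topological gerbe underlying $\alpha^{\pm1}|_\cC$, that is, for
$\pm h_a|_\cC$. Taking their fibrewise homotopy classes is the map $\epsilon$.
This proves (ii).

The Gysin morphism of $\cC\subset P\times A$ is compatible with the Leray
spectral sequences over $P$. Hence $\nu(\epsilon(h_a|_\cC))$ is the component of
$h_a\cup[\cC]$ in $H^2(P,\Z)\otimes H^3(A,\Z)$, which is zero by \eqref{key}. So
the principal $A$-bundle $\Nm(t)$ has trivial characteristic class. As
$H^1(P,\cO)=0$, it is trivial, and $\Nm(t_{ij})=b_j-b_i$ for holomorphic maps
$b_i:U_i\to A$. By \eqref{norm} we can, after a refinement, lift the $b_i$ to
line bundles of degree zero and divide the $\cN_i$ by them. This gives (i)
without changing the class of $t$ in $H^1(P,\cJ)$.
\end{proof}

\begin{Def}
Let $Q_a$ be the space of $\alpha$-twisted torsion free sheaves $\cF$ of rank
one on curves $C\in P$ such that $\cF\otimes\cN_i^{-1}\in K^n$ whenever
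$C\in U_i$. Equivalently, $Q_a$ is obtained by gluing the pieces $K^n|_{U_i}$ by
means of the $t_{ij}$.
\end{Def}

The support map $\pi:Q_a\to P$ is locally isomorphic over $P$ to $K^n\to P$. So
$Q_a$ is a compact connected complex manifold of dimension $2m$. The twisted line
bundles form a $G$-torsor $T\subset Q_a$ whose complement has codimension at
least two. All statements below hold for any choice of $\alpha$ and of the
$\cN_i$.

The next proposition has counterparts in \cite{AR} and \cite{Ab}. We include a
proof, since $G$ may have disconnected fibres and the $t_{ij}$ need not be flows
of vector fields.

\begin{Pro}\label{sympl}
The space $H^0(Q_a,\Omega^2)$ is spanned by a closed nondegenerate form, for
which $\pi$ is a Lagrangian fibration.
\end{Pro}

\begin{proof}
Let $\sigma_i$ be the symplectic form $\sigma$ of $K^n$ in the $i$-th chart.
Locally over $P\setminus\Delta$, the translation $t_{ij}$ is the time one flow of
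a vertical vector field $v$. The fibres are compact, connected and Lagrangian, so
$\iota_v\sigma=\pi^*\xi$ for a local $1$-form $\xi$, and the flow changes
$\sigma$ by $\pi^*d\xi$. Therefore $\sigma_i-\sigma_j=\pi^*\beta_{ij}$ with
closed holomorphic $2$-forms $\beta_{ij}$. They extend across $\Delta$, as one
sees by pulling back along local sections of $\pi$.

On $P$ the sheaf of closed holomorphic $2$-forms has no $H^1$, because
$H^1(P,\Omega^2)=0$ and $H^0(P,\Omega^3)=0$. So $\beta_{ij}=\beta_i-\beta_j$ with
closed $\beta_i$, and the forms $\sigma_i-\pi^*\beta_i$ glue to a closed form
which vanishes on the smooth fibres. It is nondegenerate: the identity
$(\sigma_i-\pi^*\beta_i)^m=\sigma_i^m$ holds along the smooth Lagrangian fibres,
hence everywhere.

It remains to show that $h^0(Q_a,\Omega^2)\le1$. Over $P\setminus\Delta$, filter
the holomorphic $2$-forms on a $G$-torsor by the number $w\in\{0,1,2\}$ of
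vertical differentials, which we call the weight. Holomorphic forms on a torus
are invariant. So translations by sections act trivially on the graded pieces,
and multiplication by $2$ on $G$ acts on them by $2^w$. Thus $[2]^*$ is
diagonalizable on $H^0(G|_U,\Omega^2)$ for any open $U\subset P$, and the
projector $\Pi_w$ for the eigenvalue $2^w$ kills the forms of weight less than
$w$.

Let $V_w\subset H^0(Q_a,\Omega^2)$ consist of the forms of weight at most $w$.
Transport $\omega\in V_w$ to $G|_U$ by a local section of $T$ and apply $\Pi_w$.
Another section changes the transported form only in lower weight, so the results
glue. We obtain an injection of $V_w/V_{w-1}$ into the $2^w$-eigenspace of
$H^0(G,\Omega^2)$. By Hartogs' theorem and Theorem \ref{Yo},
$H^0(G,\Omega^2)=H^0(K^0,\Omega^2)$ has dimension one.
\end{proof}

\section{The second homology group}

To compute $\pi_1$ and $H^2$ we may replace $Q_a$ by $T^\circ:=T|_{P^\circ}$.
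Let $\cH^i_R$ be the $i$-th direct image of the constant sheaf $R$ under
$T^\circ\to P^\circ$. We first describe the stalks along $\Delta$.

\begin{Lm}\label{local}
Let $U$ be a small polydisc around a point of $\Delta\cap P^\circ$, let $F$ be a
fibre of $G$ over $U\setminus\Delta$, and let $\delta\in\Lambda=H_1(F,\Z)$ be the
vanishing cycle. Then $G|_U$ has connected fibres,
$H_1(G|_U,\Z)=\Lambda/\Z\delta$ is free, and $H_2(F,\Z)\to H_2(G|_U,\Z)$ is onto.
\end{Lm}

\begin{proof}
The period lattice of the Jacobian of the nodal curve is
$\delta^\perp\subset H_1(C,\Z)$. By Lemma \ref{van}(ii), $\delta$ is primitive
and $\delta^\perp+\Lambda=H_1(C,\Z)$. So $\delta^\perp$ maps onto $H_1(A,\Z)$.
Hence the fibres of $G$ over $U\cap\Delta$ are connected, with period lattice
$\Lambda_0=\Lambda\cap\delta^\perp$.

Put $G_0=G|_{U\cap\Delta}$ and $G^*=G|_{U\setminus\Delta}$. The monodromy on
$\Lambda$ has invariants $\Lambda_0$ and, by Lemma \ref{van}(ii), coinvariants
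$\Lambda/\Z\delta$. So the Wang sequence gives
$$H_1(G^*)=\Lambda/\Z\delta\oplus\Z,\qquad H_2(F)\to H_2(G^*)\to\Lambda_0\to0,$$
where the summand $\Z$ is generated by a meridian of $\Delta$ in the zero
section. The Gysin sequence of the smooth divisor $G_0$ reads
$$H_1(G_0)\to H_2(G^*)\to H_2(G|_U)\to H_0(G_0)\to H_1(G^*)\to H_1(G|_U)\to0 .$$
Here $H_0(G_0)$ maps isomorphically onto the summand $\Z$. A class
$\lambda\in H_1(G_0)=\Lambda_0$ goes to the torus swept out by $\lambda$ along
the meridian, whose image in the Wang sequence is $\pm\lambda$. The assertions
follow.
\end{proof}

By the lemma and the universal coefficient theorem, the stalks of $\cH^1_R$ and
$\cH^2_R$ inject into the cohomology of a nearby smooth fibre. At a point of
$\Delta\cap P^\circ$ the stalks of $\cH^1_R$ and $R^1p_*R$ are
$\Hom(\Lambda/\Z\delta,R)$ and $\Hom(H_1(C,\Z)/\Z\delta,R)$. Restriction to
$\Lambda$ therefore gives an exact sequence on $P^\circ$
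\begin{equation}\label{H1}
0\to H^1(A,R)\to R^1p_*R\to\cH^1_R\to0 .
\end{equation}
By Lemma \ref{R1}, its long exact sequence yields
\begin{equation}\label{E2}
H^0(P^\circ,\cH^1_R)=0,\qquad H^1(P^\circ,\cH^1_R)=H^1(P,R^1p_*R)\simeq R^5 .
\end{equation}
It also shows that the composition of $\epsilon$ with the map to
$H^2(P^\circ,\cH^1_R)$ kills $fH^1(A,R)$ and induces an injection
$$\kappa:H^3(A,R)\hookrightarrow H^2(P^\circ,\cH^1_R).$$

The sheaves in $K^n$ have Euler characteristic zero. So the determinant of
cohomology gives a line bundle $\Theta$ on $K^n$, with class $\theta$ on the
smooth fibres. Thus $\theta$ is a global section of $\cH^2_\Z$, and by Lemma
\ref{van}(iii)
\begin{equation}\label{E02}
H^0(P^\circ,\cH^2_R)=R\,\theta .
\end{equation}
The gerbe now reappears as the obstruction to gluing the local copies of
$\Theta$.

\begin{Lm}\label{d2}
In the Leray spectral sequence of $T^\circ\to P^\circ$ we have
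$d_2\theta=\pm\kappa(a\ell)$.
\end{Lm}

\begin{proof}
It suffices to treat $R=\Z$. We use the \v Cech description of $d_2$. One
represents $\theta$ by topological line bundles over the members of a fine cover
of $P^\circ$, and chooses isomorphisms over the double intersections. Their
triple products are $\C^*$-valued functions, whose homotopy classes represent
$\pm d_2\theta$.

Take the bundle $\Theta$ in every chart, with one fixed connection. Since $G$ has
connected fibres over $P^\circ$, we may refine the cover of $P^\circ$ so that
$t_{ij}=\exp(v_{ij})$ for sections $v_{ij}$ of the Lie algebra of $G$. Identify
$\Theta$ with $t_{ij}^*\Theta$ by parallel transport along the paths
$u\mapsto\exp(uv_{ij})x$, $0\le u\le1$. The triple product at $x$ is then the
holonomy along a closed broken path. These paths are homotopic, continuously in
$x$, to the loops $u\mapsto\exp(u\lambda_{ijk})x$, where
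$\lambda_{ijk}=v_{ij}+v_{jk}+v_{ki}$.

When $x$ runs through a loop $\gamma$ in a smooth fibre, the winding number of
the holonomy is, up to sign, the degree of $\Theta$ on the torus swept out. This
is $\theta(\lambda_{ijk},\gamma)$. So $\pm d_2\theta$ is the image of the class
$(\lambda_{ijk})\in H^2(P^\circ,R^1p_*\Z)$ under \eqref{H1}. By Proposition
\ref{cocycle} that class is $\pm\epsilon(af-a\ell)$, and its image is
$\mp\kappa(a\ell)$.
\end{proof}

\begin{Th}\label{top}
Let $d$ be the largest integer dividing $a\ell$ in $H^3(A,\Z)$. Then:

(i) $Q_a$ is simply connected.

(ii) $H_2(Q_a,\Z)\simeq\Z^6\oplus\Z/d$.

(iii) $Q_a$ is not homotopy equivalent to a compact K\"ahler manifold.
\end{Th}

\begin{proof}
(i) The group $\pi_1(Q_a)$ is a quotient of the fundamental group of the torus
bundle $\pi^{-1}(P\setminus\Delta)$. Modulo the image of $\Lambda$ it is thus a
quotient of $\pi_1(P\setminus\Delta)$, which is normally generated by meridians.
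Along local sections the meridians lift to loops which are contractible in $Q_a$.
So $\Lambda\to\pi_1(Q_a)$ is onto, and $\pi_1(Q_a)=H_1(Q_a,\Z)$. The vanishing
cycles generate $\Lambda$, and they map to zero by Lemma \ref{local}.

(ii) Consider the Leray spectral sequence of $T^\circ\to P^\circ$. By Lemma
\ref{res}, applied to $T\to P$, the differentials arriving at $E^{3,0}$ vanish.
Since $\kappa$ is injective, \eqref{E2}, \eqref{E02} and Lemma \ref{d2} show that
the graded pieces of $H^2(Q_a,R)=H^2(T^\circ,R)$ are
$$E_\infty^{2,0}=Rf,\qquad E_\infty^{1,1}\simeq R^5,\qquad
E_\infty^{0,2}=\{c\,\theta\mid c\in R,\ cd=0\}.$$
Hence $b_2=6$, and $H^2(Q_a,\Z/k)=\Hom(H_2(Q_a,\Z),\Z/k)$ has $k^6\gcd(k,d)$
elements for every $k$. This determines the torsion of $H_2(Q_a,\Z)$ to be
$\Z/d$.

(iii) Let $x\in H^2(Q_a,\bR)$. Its component in $E^{0,2}_\infty$ is zero. By
\eqref{E2} its component in $E_\infty^{1,1}$ comes from $H^1(P,R^1p_*\bR)$, and
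so vanishes over $U\cap P^\circ$ for a small ball $U$ around any given point of
$P$. As $H^2(U\cap P^\circ,\bR)=0$, the class $x$ vanishes on $T^\circ|_U$, hence
on $\pi^{-1}U$. So $x$ lies in the step $F^1$ of the Leray filtration of
$\pi:Q_a\to P$, while $f$ lies in $F^2$. This filtration is multiplicative, and
$F^{2m+1}=0$. Therefore
$$f\,y\,x^{2m-2}=0\qquad\text{for all }x,y\in H^2(Q_a,\bR).$$
Since $f\ne0$, no class $x$ has the hard Lefschetz property.
\end{proof}

\section{Comparison with the Bogomolov--Guan manifolds}

We recall the construction of \cite{Gu1}, \cite{Gu2}, \cite{Bo}, in the
formulation of \cite[\S2]{KR}. Let $B$ and $E$ be elliptic curves, let
$\lambda,\lambda'$ be an oriented basis of $H_1(E,\Z)$, and let $k\ne0$ be an
integer. Let $X\to B$ be a principal $E$-bundle with characteristic class
$nk\,[\mathrm{pt}]\otimes\lambda$. Denote by $B_0\subset B^n$ and
$E_0\subset E^n$ the kernels of the sum maps, by $V\subset X^n$ the inverse image
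of $B_0$, and by $N=V/E$ its quotient by the diagonal action.

There is a principal $E_0$-bundle $M\to B_0$ with a finite \'etale map $M\to N$
over $B_0$, equivariant for $E_0$ and for the symmetric group $\fS_n$. Its
characteristic class is
\begin{equation}\label{cM}
c_M=k\,(n\eta_1-\eta,\dots,n\eta_n-\eta)\otimes\lambda\in H^2(B_0,H_1(E_0,\Z)).
\end{equation}
Here $\eta_i$ is the pull-back of the class of a point from the $i$-th factor,
and $\eta=\sum\eta_i$. The stabilizers of $\fS_n$ on $M$ are generated by
transpositions, and the locus $M'$ where the action is free has a complement of
codimension two. The Bogomolov--Guan manifold $Z$ is a resolution of $M/\fS_n$
which is an isomorphism over $M'/\fS_n$. It is simply connected and has dimension
$2n-2$.

\begin{Pro}\label{BG}
The group $H_2(Z,\Z)$ contains an element of order $n$.
\end{Pro}

\begin{proof}
Consider the real $2$-torus in $E_0$ given by
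$$\zeta(u,v)=(u\lambda+v\lambda',\,-u\lambda,\,-v\lambda',\,0,\dots,0),
\qquad u,v\in\bR/\Z .$$
Let it act on a point of $M$ whose image in $B_0$ has distinct coordinates. The
orbit lies in $M'$ and so defines a class $z\in H_2(Z,\Z)$.

We first show that $z$ is torsion. Since $H^2(M',\Q)=H^2(M,\Q)$, it suffices to
show that every class $y\in H^2(M,\Q)$ vanishes on the orbit. The restriction
$y_0$ of $y$ to a fibre is an alternating form on $H_1(E_0,\Q)$ with $d_2y_0=0$.
In a principal torus bundle $d_2$ is contraction with the characteristic class
\cite{Ho}. Hence $y_0(c_M(w),-)=0$ for all $w\in H_2(B_0,\Q)$.

The $\eta_i$ are linearly independent. Indeed, restricting a relation
$\sum r_i\eta_i=0$ to the antidiagonal curve in the factors $i$ and $j$ gives
$r_i+r_j=0$ for all $i\ne j$, and $n\ge3$. So we can choose $w$ on which the
$\eta_i$ take the values $1,-1,0,\dots,0$. Then
$c_M(w)=kn(\lambda,-\lambda,0,\dots,0)$ by \eqref{cM}, and therefore
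$y_0(\zeta)=0$.

Next we find a class in $H^2(Z,\Z/n)$ with value $1$ on $z$. The characteristic
class of $X$ is divisible by $n$, so the Leray spectral sequence gives a class
$\omega\in H^2(X,\Z/n)$ of degree one on the fibres. An Eilenberg--MacLane space
$K(\Z/n,2)$ can be chosen to be a topological abelian group. Hence
$\sum_i\mathrm{pr}_i^*\omega$ is the pull-back of a class
$\omega^{(n)}\in H^2(\Sym^nX,\Z/n)$.

The fibre product $M\times_NV$ is an $\fS_n$-equivariant principal $E$-bundle
over $M$. A transposition fixing a point of $M$ acts on the fibre over it by an
element of $E$. This element is zero, because the transposition leaves one
coordinate of $X^n$ in place. So the bundle descends to $M/\fS_n$. Its pull-back
is a principal $E$-bundle $W\to Z$ with an $E$-equivariant map $W\to\Sym^nX$.

On the fibres of $W\to Z$ the class $\omega^{(n)}$ has degree $n=0\in\Z/n$. As
$Z$ is simply connected, its pull-back to $W$ comes from a class
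$\bar\omega\in H^2(Z,\Z/n)$. The orbit of $\zeta$ lifts to $M\times_NV$, and only
the first component of $\zeta$ has nonzero degree onto $E$. Thus
$\bar\omega(z)=1$. So the order of $z$ is finite and divisible by $n$, and a
multiple of $z$ has order $n$.
\end{proof}

Putting these results together we obtain the main theorem.

\begin{Th}\label{main}
For all $n\ge3$ and $d\ge1$ there is a compact simply connected complex manifold
$Q$ of dimension $2n-2$ such that:

(i) $H^0(Q,\Omega^2)$ is spanned by a closed nondegenerate form, and $Q$ has a
Lagrangian fibration over $\bP^{n-1}$.

(ii) $H_2(Q,\Z)\simeq\Z^6\oplus\Z/d$.

(iii) $Q$ is not homotopy equivalent to a compact K\"ahler manifold.

(iv) If $n$ does not divide $d$, then $Q$ is not homotopy equivalent to a
Bogomolov--Guan manifold.
\end{Th}

\begin{proof}
In the basis of \eqref{ell} take $a=d\,e_3$ and $Q=Q_a$. Then
$a\ell=d\,e_1e_2e_3$ is $d$ times a primitive class. Proposition \ref{sympl} and
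Theorem \ref{top} give everything except (iv), which follows from (ii) and
Proposition \ref{BG}.
\end{proof}

Since deformation equivalent compact complex manifolds are diffeomorphic, we get:

\begin{Co}
In every even dimension at least four there are infinitely many deformation
classes of compact simply connected holomorphic symplectic manifolds which
contain neither a K\"ahler manifold nor a Bogomolov--Guan manifold.
\end{Co}

\begin{Rk}
Bogomolov--Guan manifolds also have $b_2=6$, see \cite{KR}. The invariant used
here is integral, and we do not claim that the rational homotopy types differ.
Nor do we decide which of the $Q_a$ with $n\mid d$ are of Bogomolov--Guan type.
\end{Rk}

\appendix
\section{Moduli of sheaves on primary Kodaira surfaces}

Let $X\to B$ be a primary Kodaira surface with fibre $E$. We recall some facts
from \cite{To} and \cite{ABT}, as summarized in \cite[\S2]{Bou}. Restriction of
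line bundles to the fibres identifies $\NS(X)$ modulo torsion with
$\Hom(B,\Pic^0E)$, and the class corresponding to $\varphi$ has square
$-2\deg\varphi$. Suppose that this group is generated by an isogeny $\varphi$ of
degree $q$, and let $\cD$ be a line bundle of class $\varphi$. Let $r\ge2$ and
$c_2$ be integers with
$$0\le n:=rc_2+(r-1)q<q/(r-1).$$
Then all torsion free sheaves of rank $r$, determinant $\cD$ and second Chern
class $c_2$ are irreducible, that is, have no subsheaves of smaller positive
rank. Their moduli space $M(r,\cD,c_2)$ is a nonempty compact holomorphic
symplectic manifold of dimension $2n$. In this appendix $n=2$ is allowed.

We compare it with Douady spaces by means of local systems of rank one.

\begin{Lm}\label{Dou}
Let $Y$ be a compact complex surface, $n\ge2$, and $\chi$ a complex character of
$\pi_1(Y^{[n]})$ with $\chi^n=1$. Then $H_*(Y^{[n]},\chi)\ne0$.
\end{Lm}

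\begin{proof}
We have $\pi_1(Y^{[n]})=\pi_1(\Sym^nY)=H_1(Y,\Z)$, see \cite{Be}, and the small
diagonal $Y\to\Sym^nY$ induces multiplication by $n$ on $H_1$. So $\chi$ is
trivial near the locus $S\subset Y^{[n]}$ of subspaces supported at one point.
Thus $S$ and a fibre $S_y$ of $S\to Y$ are cycles of complementary dimensions
with coefficients in $\chi$ and $\chi^{-1}$. Their intersection number depends
only on a neighbourhood of $y$ in $Y$, and equals $(-1)^{n-1}n$ by \cite{ES}.
\end{proof}

\begin{Th}
Let $r,n\ge2$ with $g:=\gcd(r,n)>1$. There are $X$, $\cD$ and $c_2$ as above such
that $M=M(r,\cD,c_2)$ has dimension $2n$ and no connected component of $M$ is
homotopy equivalent to a Douady space of points of a compact complex surface.
\end{Th}

\begin{proof}
Choose $q>n(r-1)$ with $q\equiv-n \pmod r$, and put $c_2=(n-(r-1)q)/r$. Note that
$g$ divides $q$. Let $E$ have no complex multiplication, and let
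$\varphi:B\to\Pic^0E$ be a cyclic isogeny of degree $q$. It generates
$\Hom(B,\Pic^0E)$. Its transpose $\varphi^t:H_1(E,\Z)\to H^1(B,\Z)$ has cokernel
$\Z/q$, so $H_1(E,\Z)$ has a basis $x_1,x_2$ with $\varphi^t(x_1)$ divisible by
$q$. Let $X\to B$ be a principal $E$-bundle with characteristic class
$[\mathrm{pt}]\otimes x_2$. Then $H_1(X,\Z)\simeq\Z^3$, and $x_1$ is primitive in
it.

We construct a loop of automorphisms of $M$. Put $x=(r/g)x_1$, and let $\tau_u$,
for $u\in\C/\Z$, be the translation of $X$ by $ux$. The loop
$u\mapsto\tau_u^*\cD\otimes\cD^{-1}$ has class $\pm\varphi^t(x)$ in
$\pi_1(\Pic^0X)=H^1(X,\Z)$, and this is divisible by $r$. So it is the $r$-th
power of a holomorphic family $\cN_u\in\Pic^0X$ with $\cN_0=\cO_X$. Define
$$\Psi:\C/\Z\times M\to M,\qquad\Psi(u,\cF)=\tau_u^*\cF\otimes\cN_u^{-1}.$$
Fix a component $M_0$, and let $\gamma_0\in H_1(M_0,\Z)$ be the class of the loop
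$\Psi(\bR/\Z,\cF)$.

The local universal sheaves form a twisted sheaf $\cE$ on $M_0\times X$. The
complex $R\cH om(\cE,\cE)$ is untwisted. Let
$D=-\mathrm{ch}_2(R\cH om(\cE,\cE))\in H^4(M_0\times X,\Q)$, and use the slant
product to define
$$\mu:H_1(M_0,\Z)\to H^3(X,\Q)\simeq H_1(X,\Q),\qquad
\mu(\gamma)=\tfrac1{2r}\,D/\gamma .$$
The values of $\mu$ are integral. Indeed, $\gamma$ is represented by an embedded
real analytic circle, which has a Stein tubular neighbourhood $U$. As
$H^2(U,\cO^*)=0$, the sheaf $\cE$ can be untwisted over $U$, and there
$D=2rc_2(\cE)-(r-1)c_1(\cE)^2$. The determinant is fixed, so $c_1(\cE)/\gamma=0$
and $\mu(\gamma)=c_2(\cE)/\gamma$.

Along the loop $\gamma_0$, the class $D$ is the pull-back of
$2n[\mathrm{pt}]\in H^4(X,\Q)$ under $(u,y)\mapsto\tau_u(y)$. Hence
$$\mu(\gamma_0)=\pm\tfrac nr\,x=\pm\tfrac ng\,x_1 .$$
Choose $\psi:H_1(X,\Z)\to\Z$ with $\psi(x_1)=1$, and put
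$\chi=\exp(2\pi i\,\psi\circ\mu/n)$. Then $\chi^n=1$ and $\chi(\gamma_0)\ne1$. By
the K\"unneth formula $\Psi^*\chi$ has no homology on $\C/\Z\times M_0$. The
identity of $M_0$ factors through $\Psi$, so $H_*(M_0,\chi)=0$. The theorem now
follows from Lemma \ref{Dou}.
\end{proof}

\end{document}
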